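\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}
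\title{The DLR equations for the $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the infinite volume $\Phi^4_3$ measures are characterised by DLR equations, at every coupling and every mass. The limits of lattice Gibbs measures, with essentially arbitrary boundary conditions, are precisely those measures whose local densities with respect to the periodic $\Phi^4_3$ measure depend only on the field near the boundary. All of these measures are locally equivalent, and they form a compact set for local convergence in total variation.
\end{abstract}

\tableofcontents

\section{Introduction}

Recall that a Gibbs state of a lattice spin system is a probability measure with prescribed conditional distributions in finite regions. The resulting equations, due to Dobrushin, Lanford and Ruelle \cite{Dob,LR}, describe the equilibrium states without reference to any limiting procedure, and questions about phases and boundary conditions are normally phrased in terms of them. For two-dimensional Euclidean fields, they were formulated by Guerra, Rosen and Simon \cite{GRS}. There, the density of a Gibbs state in a bounded region, relative to the free field, is the exponential of the renormalised interaction times a factor that sees only the boundary.

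In three dimensions, this formula is not available. The $\Phi^4_3$ measure is singular with respect to the free field \cite{BGub,HKN}, and it is not even quasi-invariant under smooth shifts (see Hairer's contribution to \cite{FP}). Infinite volume measures have been obtained as limits in many ways, see for example \cite{FO,MS,BFS,GH}, and at small coupling the Langevin dynamic on $\R^3$ has a unique invariant measure \cite{DHYZ}. These constructions do not say how two limits obtained from different boundary conditions are related in a bounded region.

The closest result is that of Barashkov and Gunaratnam \cite{BGun}. They construct the model on cylinders $[-L,L]\times\T^2$ with rough boundary conditions, and prove gluing and Markov properties across flat sections. Among their open problems \cite[Sec.~1.5]{BGun} are the characterisation of infinite volume $\Phi^4_3$ measures by DLR conditions and the effect of boundary conditions on Gibbs measures. (DLR equations for stochastic PDEs on the line were recently studied in \cite{BDV}.)

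The purpose of this article is to give such a characterisation. We replace the free field by the $\Phi^4_3$ measure on a large torus, and call a measure a Gibbs state if its local densities with respect to it depend only on the field near the boundary. Theorem~\ref{thm:main} states that the Gibbs states are exactly the thermodynamic limits of the lattice model, and that they all have the same null sets in every bounded region. The boundary conditions are arbitrary up to size $\exp(\frac12\eps^{-1/2})$, where $\eps$ is the mesh. A Markov property for each individual limit would not give this, since the issue is to compare \emph{different} limits.

Our main tool is the compensating shift by which Hairer and Mattingly \cite{HM} proved the strong Feller property for singular stochastic PDEs. They use the Jacobian of the flow to trade an infinitesimal change of the initial condition for an adapted change of the noise. Accumulating these changes makes two solutions meet exactly, and the resulting shift needs to be controlled only on an event of large probability. We use this mechanism to compensate for a change of \emph{everything outside a given region}, including the boundary condition and the volume. A solution that is only defined locally is first glued to a solution on a fixed torus. The gluing error is too rough to be a Cameron--Martin shift, but each infinitesimal piece of it can be compensated at a later time, once the Jacobian has smoothed it. This yields a local strong Feller property that is uniform in the mesh and in the boundary condition, and it is this uniformity that carries the lattice DLR equations to the limit.

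Two other ideas are borrowed. Postponing a shift in order to gain regularity is the time-shifted Girsanov method of \cite{MSu,MRS}. Our a priori bound is a lattice counterpart of the space-time localisation of Moinat and Weber \cite{MoW}.

\begin{remark}
As in \cite{GRS}, local absolute continuity is part of our definition of a Gibbs state, so that conditional distributions are prescribed for almost every boundary condition. The exceptional local events do not depend on the state. We do not attempt to classify the Gibbs states, beyond exhibiting a largest and a smallest one.
\end{remark}

The article is organised as follows. Section~\ref{sec:setup} contains the definitions, the main theorem and the results that we quote. In Section~\ref{sec:SF}, we construct the shift and deduce the local strong Feller property. Section~\ref{sec:DLR} applies it to Gibbs states. The a priori bound is proved in the appendix.

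\section{Setup}\label{sec:setup}

We fix $\lambda>0$ and $m\in\R$ throughout. The mesh $\eps$ and the side length $L\ge4$ of the torus $\T_L=\R^3/L\Z^3$ are always powers of $2$. A set $O\subset\R^3$ with $\diam O<L-1$ is identified with its image in $\T_L$. We write $V\Subset O$ if $\overline V$ is a compact subset of $O$.

\subsection{Gibbs states}

Let $O$ be an open subset of a torus or a bounded open subset of $\R^3$. Write $O_\eps$ for the set of points of $\eps\Z^3$ in $O$, and $\bar O_\eps$ for $O_\eps$ together with its nearest neighbours. For $\phi\colon\bar O_\eps\to\R$, set
\[
S_O(\phi)=\frac\eps2\sum_{\{x,y\}\cap O_\eps\ne\emptyset}(\phi_x-\phi_y)^2+\eps^3\sum_{x\in O_\eps}\Bigl(\frac\lambda4\phi_x^4+\frac{m-C_\eps}2\phi_x^2\Bigr)\;,
\]
where the first sum runs over edges. Here $C_\eps=O(\eps^{-1})$ is the mass renormalisation of \cite{HMat}. It is computed from the heat kernel on $\eps\Z^3$, and we use the same constant for all domains.

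Set $\Gamma_\eps=\exp(\eps^{-1/2})$. We denote by $\CG_\eps(O)$ the set of probability measures $\nu$ on $\R^{\bar O_\eps}$ such that
\begin{enumerate}
\item given the values on $\bar O_\eps\setminus O_\eps$, the field in $O_\eps$ has Lebesgue density proportional to $e^{-2S_O}$;
\item $\nu(\phi_x^2)\le\Gamma_\eps$ for every $x\in\bar O_\eps\setminus O_\eps$.
\end{enumerate}
Some growth restriction is unavoidable on a lattice, even for tightness. The only element of $\CG_\eps(\T_L)$ is the periodic measure $\mu^\eps_L$.

\begin{lemma}\label{lem:moment}
For $\eps$ small enough and $\nu\in\CG_\eps(O)$, one has $\nu(\phi_x^2)\le\Gamma_\eps$ for all $x\in\bar O_\eps$. In particular, for $O'\subset O$, the marginal of $\nu$ belongs to $\CG_\eps(O')$. Furthermore, $\mu_L^\eps(\phi_x^2)\lesssim\eps^{-3/2}$ uniformly in $L$.
\end{lemma}

\begin{proof}
Suppose that $a=\max_y\nu(\phi_y^2)$ is attained at $x\in O_\eps$. Integration by parts gives
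\[
\nu\bigl(\lambda\phi_x^4+(m-C_\eps)\phi_x^2-\phi_x\Delta\phi_x\bigr)=\tfrac12\eps^{-3}\;,
\]
where $\Delta$ is the lattice Laplacian. By maximality and Cauchy--Schwarz, $\nu(-\phi_x\Delta\phi_x)\ge0$. Hence $\lambda a^2\le|m-C_\eps|a+\eps^{-3}$, so that $a\lesssim\eps^{-3/2}$. All claims follow.
\end{proof}

We view lattice fields as distributions by setting $\phi(f)=\eps^3\sum_x\phi_xf(x)$. A \emph{cylinder function on $O$} is a bounded Lipschitz function of finitely many $\phi(f_i)$ with $f_i\in C_c^\infty(O)$. These functions generate a $\sigma$-algebra $\CF(O)$, and weak convergence means convergence of their expectations. Measurability of densities is always understood up to null sets.

For every $L$, the measures $\mu_L^\eps$ converge weakly as $\eps\to0$ to a translation invariant measure $\mu_L$, the periodic $\Phi^4_3$ measure. Indeed, they are tight \cite{GH}, every limit point is invariant for the continuum dynamic \cite{HMat,MW}, and that dynamic has only one invariant measure \cite{HM,HSch}; see also \cite{HSt}.

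\begin{definition}
A \emph{scaling limit on $O$} is a weak limit of measures $\nu_n\in\CG_{\eps_n}(O)$ with $\eps_n\to0$. A probability measure on $\CD'(\R^3)$ is a \emph{thermodynamic limit} if its restriction to every bounded open set $O$ is a scaling limit on $O$.
\end{definition}

By Lemma~\ref{lem:moment}, this includes every limit of periodic measures as $\eps\to0$ and $L\to\infty$. It also includes every limit of measures in growing boxes with boundary values bounded by $\Gamma_\eps^{1/2}$.

\begin{definition}\label{def:Gibbs}
A probability measure $\nu$ on $\CD'(\R^3)$ is a \emph{Gibbs state} if the following holds for every bounded open $O$, every compact $D\subset O$ and every $L>\diam O+2$. On $\CF(O)$, the measure $\nu$ has a density with respect to $\mu_L$, and this density is $\CF(O\setminus D)$-measurable. We write $\CG$ for the set of Gibbs states.
\end{definition}

To recover the familiar form of the DLR equations, note that this implies
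\[
\nu\bigl(F\,|\,\CF(O\setminus D)\bigr)=\mu_L\bigl(F\,|\,\CF(O\setminus D)\bigr)\qquad\text{$\nu$-almost surely,}
\]
for every bounded $\CF(O)$-measurable $F$. Fix versions of the right hand side along sequences $O\uparrow\R^3$ and $L\to\infty$, and call their upper limit $\Pi_DF$. By martingale convergence, the single function $\Pi_DF$ is a version of $\nu(F\,|\,\CF(\R^3\setminus D))$ for every $\nu\in\CG$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
For every $\lambda>0$ and $m\in\R$, a probability measure on $\CD'(\R^3)$ is a thermodynamic limit if and only if it is a Gibbs state. Every Gibbs state is equivalent to $\mu_L$ on $\CF(O)$, for every bounded open $O$ and every $L>\diam O+2$.
\end{theorem}

\subsection{The lattice dynamic}

We now fix a torus $\T=\T_L$, on which all constants may depend, and write $\mu^\eps=\mu_L^\eps$ and $\mu=\mu_L$. We also fix $\eta\in(-\frac23,-\frac12)$ and $\beta=\frac23$, so that $\beta+\eta>0$ and $0<1+\eta<\beta$.

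For $u\colon\T_\eps\to\R$ and $\alpha\in(0,1)$, let $[u]_\alpha$ be the H\"older seminorm and $\|u\|_\alpha=\|u\|_\infty+[u]_\alpha$. For $\alpha\in(-1,0)$, set
\[
\|u\|_\alpha=\sup r^{-\alpha}\bigl|u\bigl(r^{-3}f((\cdot-x)/r)\bigr)\bigr|\;.
\]
The supremum runs over $x\in\T_\eps$, $r\in[\eps,1]$ and $f$ supported in the unit ball with $\|f\|_{C^2}\le1$. We use the following standard bounds, which are uniform in $\eps$ (see \cite{HMat,MP} for discrete H\"older spaces). With $\nabla^\pm_i$ the forward and backward difference quotients and $\tau\in(0,1]$,
\begin{gather}
\|u\|_\eta\lesssim\|u\|_\infty\lesssim\eps^\eta\|u\|_\eta\;,\qquad\|\nabla_i^\pm u\|_\eta\lesssim[u]_{1+\eta}\;,\label{e:basic}\\
\|e^{\tau\Delta}u\|_\infty+\tau^{\beta/2}[e^{\tau\Delta}u]_\beta\lesssim\|u\|_\infty\wedge\tau^{\eta/2}\|u\|_\eta\;.\label{e:heat}
\end{gather}
Young's product estimate reads $\|ug\|_\eta\lesssim\|u\|_\eta\|g\|_\beta$. If $g$ is supported in a ball of radius $\ell\in[\eps,1]$, one has
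\begin{equation}\label{e:Young}
\|g\|_\eta\lesssim\ell^{-\eta}\|g\|_\infty\;,\qquad\|ug\|_\eta\lesssim\|u\|_\eta\bigl(\|g\|_\infty+\ell^\beta[g]_\beta\bigr)\;.
\end{equation}
For test functions at scales $r\le\ell$, the second bound is Young's estimate after rescaling by $\ell$. At scales $r>\ell$, one gains a factor $(\ell/r)^3$ from the support. We also record the identity
\begin{equation}\label{e:comm}
[\chi,\Delta]d:=\chi\Delta d-\Delta(\chi d)=d\,\Delta\chi-\sum_{i=1}^3\bigl(\nabla_i^+(d\,\nabla_i^-\chi)+\nabla_i^-(d\,\nabla_i^+\chi)\bigr)\;.
\end{equation}

Let $(W_x)_{x\in\T_\eps}$ be independent two-sided Brownian motions of variance $\eps^{-3}$ per unit time, so that $W$ is cylindrical for the norm $\|h\|_{L^2}^2=\eps^3\sum_xh_x^2$. Write $\Phi_{s,t}$ for the flow of
\begin{equation}\label{e:SDE}
d\psi=b(\psi)\,dt+dW\;,\qquad b(\psi)=\Delta\psi-\lambda\psi^3+(C_\eps-m)\psi\;,
\end{equation}
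on $\T_\eps$, and $\CP_t$ for its Markov semigroup, which preserves $\mu^\eps$. The flow is global and smooth in its initial condition.

Our only input from the theory of regularity structures \cite{reg}, apart from the convergence of $\mu^\eps$, is the local solution theory for \eqref{e:SDE} of Hairer and Matetski \cite[Secs.~5 and 7]{HMat}; see also \cite[Thm~6.4]{EH} and \cite[Thm~5.5]{HSt}. We need it in the following form.

\begin{proposition}[Local solution theory]\label{prop:local}
For every $\delta>0$ there are events $\Omega_\eps$, determined by $W$ and with $\P(\Omega_\eps)\ge1-\delta$ for all small $\eps$, with the following property. For every $R$ there are $T\in(0,1]$ and $K$, independent of $\eps$, such that on $\Omega_\eps$
\begin{equation}\label{e:local}
\|\Phi_{s,t}(u)\|_\eta\le K\;,\qquad\|Qv\|_\infty+(t-s)^{\beta/2}[Qv]_\beta\le K\|v\|_\eta\;,
\end{equation}
for all $0\le s<t\le T$, all $\|u\|_\eta\le R$ and all $v$. Here $Q=D\Phi_{s,t}(u)-e^{(t-s)\Delta}$.
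\end{proposition}

These references work with modelled distributions, so let us explain how \eqref{e:local} is read off. (They also take $L=1$, which plays no role in the proofs.) The solution is the reconstruction of a fixed point $U$ which is a sum of three terms:
\begin{itemize}
\item an explicit part, made of the stochastic convolution and the integral of its Wick cube;
\item the heat flow of $u$ minus the initial value of the explicit part;
\item the integrated remainder $N(U)$ of the nonlinearity.
\end{itemize}
The norm of the discrete model and the supremum over time of the $\eta$-norm of the explicit part are bounded in probability, uniformly in $\eps$. We take for $\Omega_\eps$ the event that they are below a large constant. On $\Omega_\eps$, the fixed point is found by a contraction in the discrete space $\CD^{\gamma,\eta}$, with $\gamma$ slightly larger than $1$. It is therefore bounded and Lipschitz in $u$, uniformly in $\eps$ and $s$.

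Since $3\eta+2>0$, the multiplication and Schauder estimates show that $N$ is bounded and Lipschitz on bounded sets, with values in $\CD^{\gamma,\bar\eta}$ for some $\bar\eta>0$. It takes values in a function-like sector whose non-constant elements have degree larger than $\beta$. Its norm thus controls $\|\cdot\|_\infty+(t-s)^{\beta/2}[\cdot]_\beta$ of its reconstruction. This gives the first bound in \eqref{e:local}, and the second one follows by taking difference quotients in $u$.

Combining \eqref{e:local} with \eqref{e:heat}, the Jacobian $J=D\Phi_{s,t}(u)$ satisfies
\begin{equation}\label{e:Jac}
\|Jv\|_\infty+(t-s)^{\beta/2}[Jv]_\beta\lesssim(t-s)^{\eta/2}\|v\|_\eta\;.
\end{equation}

\subsection{Solutions with a frozen boundary}

Let $O\subset\T$ be open and $\nu\in\CG_\eps(O)$. We write $\phi(t)$ for the process that starts from the law $\nu$, independently of $W$, solves \eqref{e:SDE} at the sites of $O_\eps$, and is constant in time at all other sites. Given its boundary values, it is a finite-dimensional gradient diffusion, so it is stationary and reversible. The next result, proved in the appendix, says that the boundary has a bounded effect on it.

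\begin{proposition}\label{prop:apriori}
Let $O'\subset O$ be open, $\chi\in C_c^\infty(O')$ and $\delta,R>0$. There exist $T,K>0$ such that, for all small $\eps$ and all $\nu\in\CG_\eps(O)$, the following holds with probability at least $1-\delta$. For every $u$ with $\|u\|_\eta\le R$, the difference $d(s)=\phi(s)-\Phi_{0,s}(u)$ satisfies $\|\chi d(T)\|_\beta\le K$. If furthermore $u=\phi(0)$ on $O'_\eps$, then $\sup_{s\le T}\|\chi d(s)\|_\beta\le K$.
\end{proposition}

Here and below, the meaning of ``small $\eps$'' may depend on the sets and on $\delta,R$, but never on $\nu$. Taking $u=0$ and using stationarity together with \eqref{e:local}, we obtain tightness.

\begin{corollary}\label{cor:tight}
For every $\alpha\in(-\frac23,-\frac12)$, $\chi\in C_c^\infty(O)$ and $\delta>0$, there is $R$ such that $\nu(\|\chi\phi\|_\alpha>R)\le\delta$ for all small $\eps$ and all $\nu\in\CG_\eps(O)$.
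\end{corollary}

In particular, the laws of $\chi\phi$ are tight in the Sobolev space $H^{-4}(\T)$ as $\eps\to0$, and so are their laws under all scaling limits on $O$. Weak convergence therefore implies convergence in law of $\chi\phi$ in that space.

\section{Local strong Feller property}\label{sec:SF}

Throughout this section, we fix open sets $V\Subset O'\Subset O\subset\T$. We also fix a function $\chi_0\in C_c^\infty(O)$ equal to $1$ on $O'$, and a function $\chi\in C_c^\infty(O')$ equal to $1$ on $V$. Given $\nu\in\CG_\eps(O)$ and the corresponding process $\phi$, we set
\[
u=\chi_0\phi(0)\;,
\]
viewed as a field on $\T_\eps$. We allow for a $\sigma$-algebra $\CA_0$ that is independent of $W$ and for which $\phi(0)$ is measurable. ``Adapted'' refers to the filtration generated by $\CA_0$ and the increments of $W$ after time $0$.

\subsection{Construction of the compensating shift}

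We show that a solution on the torus can be steered so as to agree with $\phi$ on $V$ at a given time.

\begin{theorem}\label{thm:shift}
For every $\delta,R>0$ there exist $T,K>0$ such that the following holds for all small $\eps$, all $\nu\in\CG_\eps(O)$, all $t\in(0,T]$ and every $\CA_0$-measurable field $\bar u$. There is an adapted process $h$ such that:
\begin{enumerate}
\item The solution to $d\psi^h=(b(\psi^h)+h)\,ds+dW$ on $\T_\eps$ with $\psi^h(0)=\bar u$ satisfies $\psi^h(t)=\phi(t)$ on $V_\eps$.
\item Outside an event of probability at most $\delta$, if $\|u\|_\eta\vee\|\bar u\|_\eta\le R$ then
\begin{equation}\label{e:cost}
\int_0^t\|h(r)\|_{L^2}^2\,dr\le K\bigl(t^{1+\eta}+t^{\eta-1}\|u-\bar u\|_\eta^2\bigr)\;.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\psi(s)=\Phi_{0,s}(u)$ and $d=\phi-\psi$, so that $d(0)=0$ on $O'_\eps$. Consider the glued field $\tilde\psi=\psi+\chi d$. It starts from $u$, agrees with $\phi$ on $V_\eps$, and solves
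\[
d\tilde\psi=\bigl(b(\tilde\psi)+E\bigr)\,ds+dW\;,\qquad E=\chi\bigl(b(\phi)-b(\psi)\bigr)-\bigl(b(\tilde\psi)-b(\psi)\bigr)\;.
\]
When the cubes are expanded, the terms that are linear in $d$ and contain no Laplacian cancel. These include $C_\eps d$ and $\psi^2d$, and we are left with
\begin{equation}\label{e:E}
E=[\chi,\Delta]d-3\lambda(\chi-\chi^2)\psi d^2-\lambda(\chi-\chi^3)d^3\;.
\end{equation}

We now prescribe the controlled trajectory and then read off the shift. With
\[
u_r=\bar u+\frac{2r}t(u-\bar u)\;,\qquad\sigma(r)=2r-t\;,
\]
we set
\[
\psi^h(r)=\begin{cases}\Phi_{0,r}(u_r)&\text{for }r\le t/2\;,\\[2pt]\Phi_{\sigma(r),r}\bigl(\tilde\psi(\sigma(r))\bigr)&\text{for }r\ge t/2\;.\end{cases}
\]
The two expressions agree at $r=t/2$. One has $\psi^h(0)=\bar u$ and $\psi^h(t)=\tilde\psi(t)$, and $\psi^h$ is adapted because $\sigma(r)\le r$.

To differentiate it, write $\Phi_{s,r}(v)=W(r)+Y_{s,r}(v-W(s))$, where $Y$ is the flow of the ODE $\dot y=b(y+W)$. This flow is jointly $C^1$, and $\partial_sY_{s,r}(y)=-DY_{s,r}(y)\,b(y+W(s))$. Since $\tilde\psi-W$ is $C^1$ with derivative $b(\tilde\psi)+E$, it follows that
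\[
\partial_s\bigl[\Phi_{s,r}(\tilde\psi(s))\bigr]=D\Phi_{s,r}(\tilde\psi(s))\,E(s)\;.
\]
Hence $\psi^h$ solves the equation in the first statement, with
\[
h(r)=\begin{cases}\dfrac2t\,D\Phi_{0,r}(u_r)(u-\bar u)&\text{for }r<t/2\;,\\[6pt]2\,D\Phi_{\sigma(r),r}\bigl(\tilde\psi(\sigma(r))\bigr)E(\sigma(r))&\text{for }r\ge t/2\;.\end{cases}
\]

It remains to prove \eqref{e:cost}. Apply Propositions~\ref{prop:local} and \ref{prop:apriori} with $\delta/2$, the latter with a cutoff in $C_c^\infty(O')$ that equals $1$ near $\supp\chi$. Outside an event of probability $\delta$, and if $\|u\|_\eta\le R$, they bound $\|\psi(s)\|_\eta$ and the $\beta$-norm of $d(s)$ near $\supp\chi$ for $s\le T$. By \eqref{e:basic}, \eqref{e:comm}, \eqref{e:E} and Young's estimate, there is then a constant $R'$ such that
\[
\|\tilde\psi(s)\|_\eta+\|E(s)\|_\eta\le R'\;,\qquad s\le T\;.
\]
We decrease $T$ so that \eqref{e:Jac} holds for initial conditions of norm at most $R\vee R'$. Since $r-\sigma(r)=t-r$, this yields
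\[
\|h(r)\|_\infty\lesssim t^{-1}r^{\eta/2}\|u-\bar u\|_\eta\quad(r<t/2)\;,\qquad\|h(r)\|_\infty\lesssim(t-r)^{\eta/2}\quad(r\ge t/2)\;.
\]
Both bounds are square integrable because $\eta>-1$, and \eqref{e:cost} follows.
\end{proof}

\subsection{Comparison with the periodic dynamic}

We use the shift in two ways. A shift of bounded size gives absolute continuity, and a small one gives closeness in total variation.

Given $B>0$, let $h^B$ be equal to $h$ until $\int_0^r\|h\|_{L^2}^2$ reaches $B$, and to $0$ afterwards. Let $\psi^B$ be the solution with shift $h^B$, and set
\[
\CE=\exp\Bigl(-\int_0^t\langle h^B,dW\rangle-\frac12\int_0^t\|h^B\|_{L^2}^2\,dr\Bigr)\;.
\]
By Girsanov's theorem, the conditional law of $\psi^B(t)$ given $\CA_0$ under the measure $\CE\P$ is $\CP_t(\bar u,\cdot)$. Moreover,
\begin{equation}\label{e:Girsanov}
\E\,\CE^{-1}\le e^B\;,\qquad\E(-\log\CE\,|\,\CA_0)\le B/2\;.
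\end{equation}
If the left hand side of \eqref{e:cost} is at most $B$, then $\psi^B(t)=\phi(t)$ on $V_\eps$. As in \cite{HM}, no bound on $h$ is needed on the complementary event.

\begin{theorem}\label{thm:ac}
For every $\delta>0$ there is $C$ such that, for all small $\eps$, all $\nu\in\CG_\eps(O)$ and every event $A$ depending only on the field in $V_\eps$,
\[
\nu(A)\le\delta+C\mu^\eps(A)^{1/2}\;.
\]
\end{theorem}

\begin{proof}
Let $\bar u$ have law $\mu^\eps$ and be independent of $(\phi(0),W)$. By Corollary~\ref{cor:tight}, applied to $O$ and to $\T$, we can choose $R$ such that each of $\|u\|_\eta$ and $\|\bar u\|_\eta$ exceeds $R$ with probability at most $\delta$. Apply Theorem~\ref{thm:shift} with $t=T$, and let $B=K(T^{1+\eta}+4R^2T^{\eta-1})$. Under $\CE\P$, the law of $\psi^B(t)$ is $\mu^\eps$. By stationarity, Cauchy--Schwarz and \eqref{e:Girsanov},
\[
\nu(A)=\P(\phi(t)\in A)\le3\delta+\P(\psi^B(t)\in A)\le3\delta+e^{B/2}\mu^\eps(A)^{1/2}\;.
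\]
The claim follows since $\delta$ was arbitrary.
\end{proof}

The second statement is the local strong Feller property. After a short time, any bounded observable of $V$, however fine, is approximately a Lipschitz function of finitely many averages of the initial field in $O$.

\begin{theorem}\label{thm:SF}
For every $\delta>0$ there exist $t\in(0,\delta]$, a constant $C$ and $f_1,\dots,f_N\in C_c^\infty(O)$ with the following property. Write $\pi\phi=(\phi(f_i))_{i\le N}$. For all small $\eps$ and every measurable $H\colon\R^{V_\eps}\to[-1,1]$, there is a $C$-Lipschitz function $g\colon\R^N\to[-1,1]$ such that, for all $\nu\in\CG_\eps(O)$,
\[
\E\,\bigl|\E\bigl(H(\phi(t))\,|\,\phi(0)\bigr)-g(\pi\phi(0))\bigr|\le\delta\;.
\]
\end{theorem}

\begin{proof}
Fix $\alpha\in(\eta,-\frac12)$ and choose $R$ such that $\P(\|u\|_\alpha>R)\le\delta$. Recall that $\|u\|_\eta\le\|u\|_\alpha$. Let $T,K$ be given by Theorem~\ref{thm:shift} for $\delta$ and $R+1$. Choose $t\le T\wedge\delta$ with $Kt^{1+\eta}\le\delta^2$, and then $a\in(0,1]$ with $Kt^{\eta-1}a^2\le\delta^2$.

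Let $S_n$ be a smooth Fourier cutoff at frequency $n$. For $\eps$ small, one has $\|u-S_nu\|_\eta\lesssim n^{\eta-\alpha}\|u\|_\alpha$, and we fix $n$ so that this is at most $a/2$ when $\|u\|_\alpha\le R$. Since $u=\chi_0\phi(0)$, we can write $S_nu=\sum_{i\le N}(\pi\phi(0))_i\,e_i$, with trigonometric polynomials $e_i$ and test functions $f_i\in C_c^\infty(O)$ that do not depend on $\eps$.

Let $G_i$ be standard Gaussian variables, independent of each other and of $(\phi(0),W)$. Choose $\varsigma>0$ so that $\|\varsigma\sum_iG_ie_i\|_\eta\le a/2$ with probability at least $1-\delta$, and set
\[
\bar u=S_nu+\varsigma\sum_iG_ie_i\;,\qquad g(y)=\E\,(\CP_tH)\Bigl(\sum_i(y_i+\varsigma G_i)e_i\Bigr)\;.
\]
The function $g$ is the convolution of a function bounded by $1$ with a fixed Gaussian density. It is therefore Lipschitz, uniformly in $H$ and $\eps$, and it does not depend on $\nu$.

Outside an event of probability $3\delta$, the left hand side of \eqref{e:cost} is at most $B=2\delta^2$. By \eqref{e:Girsanov} and Pinsker's inequality, $|\E(H(\psi^B(t))\,|\,\CA_0)-\CP_tH(\bar u)|\le2\delta$. Hence
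\[
\E\,\bigl|\E\bigl(H(\phi(t))\,|\,\CA_0\bigr)-\CP_tH(\bar u)\bigr|\le8\delta\;.
\]
Conditioning on $\phi(0)$ turns $\CP_tH(\bar u)$ into $g(\pi\phi(0))$. We conclude by replacing $\delta$ with $\delta/8$.
\end{proof}

\section{Application to Gibbs states}\label{sec:DLR}

On the lattice, the density of one Gibbs measure with respect to another depends only on the boundary values. It is however a function of microscopic variables, and nothing a priori prevents these from carrying information about distant parts of the limiting field. We first show that the local strong Feller property rules this out.

\subsection{Locality of weak limits}

\begin{proposition}\label{prop:locality}
Let $V\Subset O\subset\T$ be open, let $\eps_n\to0$, and let $H_n$ be uniformly bounded functions of the field in $V_{\eps_n}$. Then there is a bounded $\CF(O)$-measurable function $H$ such that, along a subsequence,
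\[
\mu^{\eps_n}(H_nF)\to\mu(HF)
\]
for every cylinder function $F$ on $\T$.
\end{proposition}

\begin{proof}
We may assume that $|H_n|\le1$. The joint laws of $(\phi,H_n)$ under $\mu^{\eps_n}$ are tight in $H^{-4}(\T)\times[-1,1]$. Pass to a convergent subsequence, and let $H$ be the conditional expectation of the second component given the first. The required convergence then holds, and it remains to show that $H$ is $\CF(O)$-measurable.

Start $\phi(t)$ from $\mu^{\eps_n}$, with all sites outside $O$ frozen. This process is reversible, so the spectral theorem bounds its increments by its Dirichlet form:
\[
\E\,|\phi(t)(f)-\phi(0)(f)|^2\le t\|f\|_{L^2}^2\;.
\]
For a cylinder function $F$, it follows that $\E|F(\phi(t))-F(\phi(0))|\le C_F\sqrt t$, uniformly in $n$.

Fix $\delta>0$, and let $t$, $\pi$ and $g_n$ be given by Theorem~\ref{thm:SF} for $H_n$. Write $\mu^{\eps_n}(H_nF)=\E\,H_n(\phi(t))F(\phi(t))$, replace $F(\phi(t))$ by $F(\phi(0))$, and condition on $\phi(0)$. This gives
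\[
\bigl|\mu^{\eps_n}(H_nF)-\mu^{\eps_n}\bigl((g_n\circ\pi)F\bigr)\bigr|\le C_F\sqrt\delta+\delta\|F\|_\infty\;.
\]
By the Arzel\`a--Ascoli theorem, a subsequence of $g_n$ converges locally uniformly to some $g$. The function $G_\delta=g\circ\pi$ is $\CF(O)$-measurable, bounded by $1$, and satisfies
\[
|\mu(HF)-\mu(G_\delta F)|\le C_F\sqrt\delta+\delta\|F\|_\infty
\]
for every cylinder function $F$. Thus $G_\delta\to H$ weakly in $L^2(\mu)$ as $\delta\to0$. The subspace of $\CF(O)$-measurable functions is weakly closed, so it contains $H$.
\end{proof}

\subsection{Scaling limits satisfy the DLR equations}

\begin{theorem}\label{thm:DLR}
Let $O\Subset\hat O\subset\T$ be open, and let $\nu$ be a scaling limit on $\hat O$. On $\CF(O)$, the measure $\nu$ has a density $\rho$ with respect to $\mu$, which is $\CF(O\setminus D)$-measurable for every compact $D\subset O$. Furthermore,
\begin{equation}\label{e:UI}
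\mu\bigl((\rho-k)_+\bigr)\le\omega(k)\;,
\end{equation}
where $\omega(k)\to0$ as $k\to\infty$ and the function $\omega$ does not depend on $\nu$.
\end{theorem}

\begin{proof}
Let $\nu_n\in\CG_{\eps_n}(\hat O)$ converge to $\nu$, and write $\mu_n=\mu^{\eps_n}$. Fix $D$ and an open set $U$ with $D\subset U\Subset O$.

For large $n$, the marginals of $\nu_n$ and $\mu_n$ on $\bar U_{\eps_n}$ both have positive Lebesgue densities. They also have the same conditional law given the values on $\bar U_{\eps_n}\setminus U_{\eps_n}$. The ratio $\rho_n$ of these densities is therefore a function of the field within distance $\eps_n$ of $\partial U$.

Since $\mu_n(\rho_n>k)\le1/k$, Theorem~\ref{thm:ac} for the pair $O\Subset\hat O$ yields
\begin{equation}\label{e:UIn}
\limsup_{n\to\infty}\mu_n\bigl((\rho_n-k)_+\bigr)\le\limsup_{n\to\infty}\nu_n(\rho_n>k)\le\omega(k):=\inf_{\delta>0}\bigl(\delta+C(\delta)k^{-1/2}\bigr)\;.
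\end{equation}
The function $\omega$ tends to $0$ and depends neither on $\nu$ nor on $U$.

Now $\partial U$ is a compact subset of $O\setminus D$. By Proposition~\ref{prop:locality} and a diagonal argument, there is a subsequence along which $\rho_n\wedge k$ has, for every integer $k$, an $\CF(O\setminus D)$-measurable weak limit $\rho^{(k)}\le k$. These limits increase with $k$. By \eqref{e:UIn}, their supremum $\rho_U$ satisfies $\mu(\rho_U-\rho^{(k)})\le\omega(k)$, and hence \eqref{e:UI}.

If $F$ is a cylinder function on $U$, then $\nu_n(F)=\mu_n(\rho_nF)$, so that $|\nu(F)-\mu(\rho^{(k)}F)|\le\omega(k)\|F\|_\infty$. Letting $k\to\infty$, we get $\nu(F)=\mu(\rho_UF)$.

Finally, let $U$ increase to $O$ along a sequence. The functions $\rho_U$ are uniformly integrable, so they have a weak limit point $\rho$ in $L^1(\mu)$. It is $\CF(O\setminus D)$-measurable and satisfies \eqref{e:UI}. One has $\nu(F)=\mu(\rho F)$ for every cylinder function on $O$, so $\rho$ is the density of $\nu$ on $\CF(O)$.
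\end{proof}

To show that the densities are positive, we apply this result to a field assembled from two independent samples.

\begin{proposition}\label{prop:equiv}
In the setting of Theorem~\ref{thm:DLR}, the measures $\nu$ and $\mu$ are equivalent on $\CF(O)$. If $O_1,O_2\subset\T$ are open with disjoint closures, then on $\CF(O_1\cup O_2)$ the measure $\mu$ is equivalent to the product of its two marginals.
\end{proposition}

\begin{proof}
Choose open sets $\hat O_i\Supset O_i$ that still have disjoint closures. For small $\eps$, the product of the marginals of $\mu^\eps$ belongs to $\CG_\eps(\hat O_1\cup\hat O_2)$. The product of the marginals of $\mu$ is thus a scaling limit on $\hat O_1\cup\hat O_2$. By Theorem~\ref{thm:DLR}, it is absolutely continuous with respect to $\mu$ on $\CF(O_1\cup O_2)$. In particular,
\begin{equation}\label{e:product}
\mu(A_1\cap A_2)=0\quad\Longrightarrow\quad\mu(A_1)\mu(A_2)=0\;,\qquad A_i\in\CF(O_i)\;.
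\end{equation}

Now choose an open set $U\Subset\hat O$ and a compact set $D\subset U$ whose interior contains $\overline O$. The density $\rho$ of $\nu$ on $\CF(U)$ is $\CF(U\setminus D)$-measurable. If $A\in\CF(O)$ and $\nu(A)=0$, then $\mu(A\cap\{\rho>0\})=0$. Since $O$ and $U\setminus D$ have disjoint closures and $\mu(\rho>0)>0$, we deduce from \eqref{e:product} that $\mu(A)=0$. This proves the first claim. The second claim is the first one applied to the product measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\nu$ be a thermodynamic limit, and let $O$ and $L$ be as in Definition~\ref{def:Gibbs}. Apply Theorem~\ref{thm:DLR} and Proposition~\ref{prop:equiv}, with $\hat O$ the $\frac12$-neighbourhood of $O$. They show that $\nu$ is a Gibbs state and that it is equivalent to $\mu_L$ on $\CF(O)$.

Conversely, let $\nu\in\CG$ and let $O$ be bounded and open. Choose a bounded open $U\supset\overline O$ and $L>\diam U+2$. The density $\rho$ of $\nu$ with respect to $\mu_L$ on $\CF(U)$ is $\CF(U\setminus\overline O)$-measurable. It is therefore the limit in $L^1(\mu_L)$ of strictly positive cylinder functions $\rho_k$ on $U\setminus\overline O$. Set
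\[
\nu_k^\eps=\frac{\rho_k\,\mu_L^\eps}{\mu_L^\eps(\rho_k)}\;.
\]
Since $\rho_k$ does not depend on the field in $O_\eps$, this measure has the same conditional law in $O_\eps$ as $\mu^\eps_L$. By Lemma~\ref{lem:moment}, it satisfies $\nu_k^\eps(\phi_x^2)\le C_k\eps^{-3/2}$.

As $\eps\to0$, the measures $\nu_k^\eps$ converge to $\rho_k\mu_L/\mu_L(\rho_k)$ in law on $H^{-4}(\T_L)$. These limits converge in turn to $\rho\mu_L$ as $k\to\infty$. Letting $k=k(\eps)$ tend to infinity slowly enough, we obtain measures $\nu^\eps$ such that
\begin{equation}\label{e:approx}
\nu^\eps\in\CG_\eps(O)\;,\qquad\max_x\nu^\eps(\phi_x^2)\le\eps^{-2}\;,\qquad\nu^\eps\to\nu\quad\text{on $O$ as }\eps\to0\;.
\end{equation}
Hence $\nu$ is a thermodynamic limit.
\end{proof}

\subsection{Some consequences}

Our first corollary says that separated regions are independent up to a density. It holds in every phase, including at the critical point, and is immediate from Theorem~\ref{thm:main} and Proposition~\ref{prop:equiv}.

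\begin{corollary}
Let $\nu\in\CG$ and let $O_1,O_2$ be bounded open sets with disjoint closures. The joint law under $\nu$ of the restrictions of the field to $O_1$ and $O_2$ is equivalent to the product of its marginals.
\end{corollary}

\begin{corollary}\label{cor:compact}
Let $O_j\uparrow\R^3$ and let $\nu_j$ be a scaling limit on $O_j$. Then a subsequence of $\nu_j$ converges weakly to a Gibbs state. The set $\CG$ is non-empty and convex, and it is compact for the topology of convergence in total variation on $\CF(V)$ for all bounded open $V$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:tight}, a subsequence converges weakly to some $\nu$. Fix $O$, $D$ and $L$ as in Definition~\ref{def:Gibbs}. For large $j$, Theorem~\ref{thm:DLR} shows that the densities of $\nu_j$ on $\CF(O)$ are $\CF(O\setminus D)$-measurable and uniformly integrable. Any weak limit point in $L^1(\mu_L)$ is an $\CF(O\setminus D)$-measurable density for $\nu$, so $\nu\in\CG$.

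Since scaling limits exist on every $O_j$, the set $\CG$ is non-empty. It is convex by its definition, and weakly sequentially compact by Theorem~\ref{thm:main} and what we just proved.

It remains to upgrade weak convergence to convergence in total variation. Let $\nu,\nu'\in\CG$ and $V\Subset O$, and let $H$ be a cylinder function on $V$ with $|H|\le1$. Approximate $\nu$ and $\nu'$ as in \eqref{e:approx} and apply Theorem~\ref{thm:SF}. Since $g$ there does not depend on the measure, we find in the limit a $C$-Lipschitz function $g$ with $|g|\le1$ and
\[
|\nu(H)-\nu'(H)|\le2\delta+|\nu(g\circ\pi)-\nu'(g\circ\pi)|\;.
\]
Here $C$ and $\pi$ depend only on $\delta$, $V$ and $O$. The last term is bounded by a multiple of the bounded Lipschitz distance between the laws of $\pi\phi$ under $\nu$ and $\nu'$. Taking the supremum over $H$ concludes the proof.
\end{proof}

Finally, the classical monotonicity argument (see \cite{FS} for two-dimensional fields) now describes the extreme effect of boundary conditions. Write $\nu\le\nu'$ if $\nu(F)\le\nu'(F)$ for every cylinder function $F$ that is an increasing function of variables $\phi(f_i)$ with $f_i\ge0$. These functions separate measures, so this is a partial order.

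\begin{corollary}
There are translation invariant Gibbs states $\nu^\pm$, exchanged by $\phi\mapsto-\phi$, such that $\nu^-\le\nu\le\nu^+$ for every $\nu\in\CG$. In particular, the Gibbs state is unique if and only if $\nu^+$ is invariant under $\phi\mapsto-\phi$.
\end{corollary}

\begin{proof}
Let $\nu_j^+$ be a scaling limit on $O_j=(-j,j)^3$ of the lattice measures with constant boundary value $\Gamma_\eps^{1/2}$. By Corollary~\ref{cor:compact}, these have a limit point $\nu^+\in\CG$.

Given $\nu\in\CG$, the boundary values of the measures \eqref{e:approx} on $O_j$ are below $\Gamma_\eps^{1/2}$ with probability tending to $1$. The lattice model is ferromagnetic, so its Gibbs measures increase with the boundary values. Hence $\nu\le\nu_j^+$ on $O_j$, and therefore $\nu\le\nu^+$.

The set $\CG$ is preserved by translations and by $\phi\mapsto-\phi$, since the $\mu_L$ are. Translations preserve the order and the sign change reverses it. All claims now follow from the uniqueness of the largest element of $\CG$.
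\end{proof}

\appendix
\section{Proof of the a priori bound}

In this appendix, we prove Proposition~\ref{prop:apriori}. Let $\psi(s)=\Phi_{0,s}(u)$ with $\|u\|_\eta\le R$. Apply Proposition~\ref{prop:local} with $\delta/2$, first for $R$ and then for the resulting bound on $\psi$. We obtain $T$ and $K_0$ such that, on $\Omega_\eps$, one has $\|\psi(s)\|_\eta\le K_0$ for $s\le T$, and the operators
\[
J_{s,t}=D\Phi_{s,t}(\psi(s))=e^{(t-s)\Delta}+Q_{s,t}
\]
satisfy \eqref{e:local} and \eqref{e:Jac}. From now on we work on $\Omega_\eps$, and implicit constants may depend on $K_0$.

At the sites of $O_\eps$, the difference $d=\phi-\psi$ solves
\begin{equation}\label{e:d}
\partial_td=\Delta d-qd-3\lambda\psi d^2-\lambda d^3\;,\qquad q=3\lambda\psi^2+m-C_\eps\;,
\end{equation}
and $J_{s,t}$ is the propagator of $\Delta-q$ on $\T_\eps$. By \eqref{e:basic}, we have the crude bounds
\begin{equation}\label{e:crude}
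\|\psi\|_\infty\lesssim\eps^{-1}\;,\qquad\|q\|_\infty\lesssim\eps^{-2}\;.
\end{equation}

Given a constant $\Lambda\ge2$, we say that a point $(t,x)$ is \emph{$M$-regular} if
\[
|d(t,x)|\le M\;,\qquad|d(t,x)-d(t,y)|\le\Lambda M^{1+\beta}|x-y|^\beta\;,
\]
for all $y\in\bar O_\eps$ with $|x-y|\le1/M$. The second condition is void if $M>1/\eps$. Set $\vartheta=(1-e^{-3\lambda})/6$ and $\theta=1-\vartheta\in(\frac56,1)$. The next lemma says that the cubic term improves regularity by a fixed factor on the parabolic scale $1/M$.

\begin{lemma}\label{lem:step}
There are $\Lambda$, $A$ and $M_*$, independent of $\eps$, such that the following holds for all $M\ge M_*$ and $t\le T$. Suppose that the closed ball $B$ with centre $x$ and radius $2A/M+\eps$ is contained in $O$, and that either $t\ge M^{-2}$ or $d(0)=0$ on $B$. If all points of $[(t-M^{-2})_+,t]\times B$ are $M$-regular, then $(t,x)$ is $\theta M$-regular.
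\end{lemma}

\begin{proof}
Set $s_0=(t-M^{-2})_+$, $k=3\lambda M^2$ and $f(a)=ka-\lambda a^3$. The function $f$ is odd and increasing on $[-M,M]$, so $|f|\le\frac23kM$ there. We will use the bound
\begin{equation}\label{e:gain}
e^{-k(t-s_0)}M\,\mathbf 1_{t\ge M^{-2}}+\int_{s_0}^te^{-k(t-s)}\tfrac23kM\,ds\le(1-2\vartheta)M\;.
\end{equation}
It is an equality for $t\ge M^{-2}$. Otherwise the left hand side is at most $\frac23M$.

\medskip\noindent\emph{Scales below the mesh.}
Suppose first that $\eps M\ge A_1$, with $A_1\ge2$ to be chosen. At the site $x$, equation \eqref{e:d} reads $\partial_td=-kd+f(d)+e$. By \eqref{e:crude},
\[
|e|\lesssim\eps^{-2}M+\eps^{-1}M^2\lesssim M^3/A_1\;.
\]
By \eqref{e:gain}, we get $|d(t,x)|\le(1-2\vartheta)M+CM/A_1$, which is at most $\theta M$ if $A_1$ is large enough. We fix such an $A_1$. Since $\theta M>1/\eps$, there is nothing else to check in this case.

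\medskip\noindent\emph{Scales above the mesh.}
Suppose now that $\eps M<A_1$. Take $A\ge4A_1$, $M_*\ge4A$ and $\ell=A/M$, so that $4\eps\le\ell\le\frac14$. Let $\zeta$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $B(x,\ell/2)$, supported in $B(x,\ell)$, and with $|\nabla^j\zeta|\lesssim\ell^{-j}$.

For $s\in[s_0,t]$, the function $d(s)$ is bounded by $M$ on $B$, and its $\beta$-H\"older seminorm there is at most $\Lambda M^{1+\beta}$. (For points further apart than $1/M$, use $\Lambda\ge2$.) The function $w=\zeta d$ satisfies
\begin{equation}\label{e:Duhamel}
w(t)=e^{-k(t-s_0)}J_{s_0,t}w(s_0)+\int_{s_0}^te^{-k(t-s)}J_{s,t}\bigl(\zeta f(d)+e\bigr)(s)\,ds\;,
\end{equation}
where now $e=[\zeta,\Delta]d-3\lambda\zeta\psi d^2$, and where $w(s_0)=0$ if $t<M^{-2}$. We estimate \eqref{e:Duhamel} in the norm $\tn{v}=\|v\|_\infty+M^{-\beta}[v]_\beta$, and split it into three contributions.

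The first contribution comes from $w(s_0)$ and $\zeta f(d)$, with $J$ replaced by the heat semigroup. Since the latter contracts the supremum norm, \eqref{e:gain} bounds this contribution by $(1-2\vartheta)M$. By \eqref{e:heat}, its $\beta$-H\"older seminorm is at most $C_0M^{1+\beta}$, with $C_0$ independent of $\Lambda$ and $A$.

The second contribution comes from the same two terms, with $J$ replaced by $Q$. By \eqref{e:Young}, one has $\|w(s_0)\|_\eta\lesssim\ell^{-\eta}M$ and $\|\zeta f(d)\|_\eta\lesssim\ell^{-\eta}M^3$. By \eqref{e:local}, one has $\tn{Q_{s,t}v}\lesssim(M^2(t-s))^{-\beta/2}\|v\|_\eta$ for $s\in[s_0,t)$. The norm of this contribution is thus bounded by a multiple of
\[
\ell^{-\eta}M=A^{-\eta}M^{1+\eta}\;.
\]

The third contribution comes from $e$. The functions $d\,\nabla^\pm_i\zeta$ have supremum norm $O(M/\ell)$ and $\beta$-H\"older seminorm $O(\Lambda M^{1+\beta}/\ell)$. Interpolating, their $(1+\eta)$-H\"older seminorm is $O(\Lambda M^{2+\eta}/\ell)$. It then follows from \eqref{e:basic}, \eqref{e:Young} and \eqref{e:comm} that
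\[
\|[\zeta,\Delta]d\|_\eta\lesssim\frac{\Lambda M^{2+\eta}}\ell+\ell^{-2-\eta}M\lesssim\frac{\Lambda M^{3+\eta}}A\;,\qquad\|\zeta\psi d^2\|_\eta\lesssim\Lambda A^\beta M^2\;.
\]
By \eqref{e:Jac} and since $\beta-\eta<2$, we have
\[
\int_{s_0}^t\tn{J_{s,t}e(s)}\,ds\lesssim M^{-2-\eta}\sup_s\|e(s)\|_\eta\lesssim\frac{\Lambda M}A+\Lambda A^\beta M^{-\eta}\;.
\]

We now choose $\Lambda\ge2$ with $\Lambda\theta^{1+\beta}\ge C_0+1$, then $A$ large, and then $M_*$ large. Since $-\eta<1$ and $1+\eta<1$, this can be done so that the second and third contributions together have norm at most $\vartheta M$. It follows that
\[
\|w(t)\|_\infty\le\theta M\;,\qquad[w(t)]_\beta\le(C_0+1)M^{1+\beta}\le\Lambda(\theta M)^{1+\beta}\;.
\]
Since $w=d$ within distance $1/(\theta M)\le\ell/2$ of $x$, the point $(t,x)$ is $\theta M$-regular.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
By Lemma~\ref{lem:moment} and a union bound, the probability that $|\phi(0)|$ exceeds $\Gamma_\eps/2$ somewhere on $\bar O_\eps$ is $O(\eps^{-3}/\Gamma_\eps)$. For small $\eps$ this is less than $\delta/2$, and we discard this event.

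Then $|d|<\Gamma_\eps$ at time $0$, and also at the frozen sites for all $s\le T$. Suppose that $|d|$ reached the value $\Gamma_\eps$ for the first time at some site of $O_\eps$. By \eqref{e:d} and \eqref{e:crude}, its time derivative there would be at most
\[
C\eps^{-2}\Gamma_\eps+C\eps^{-1}\Gamma_\eps^2-\lambda\Gamma_\eps^3<0\;,
\]
which is impossible. Since $\Gamma_\eps>1/\eps$, all points of $[0,T]\times O_\eps$ are thus $\Gamma_\eps$-regular.

Let $\bar M\ge M_*$, set $M_j=\theta^j\Gamma_\eps$, and let $n$ be the first index with $M_n<\bar M$. Set
\[
r_j=\sum_{i<j}\Bigl(\frac{2A}{M_i}+\eps\Bigr)\;,\qquad t_j=\sum_{i<j}M_i^{-2}\;.
\]
By Lemma~\ref{lem:step} and induction over $j\le n$, every point $(t,x)$ with $t\in[t_j,T]$ and $x$ at distance more than $r_j$ from the complement of $O'$ is $M_j$-regular. If $d(0)=0$ on $O'_\eps$, the same induction gives this for all $t\in[0,T]$.

Since $n\lesssim\log\Gamma_\eps=\eps^{-1/2}$ and the $M_j$ decrease geometrically, we have
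\[
r_n\lesssim\bar M^{-1}+\eps^{1/2}\;,\qquad t_n\lesssim\bar M^{-2}\;.
\]
Choose $\bar M$ large, independently of $\eps$ and $\nu$, so that for all small $\eps$ one has $t_n\le T$ and $\supp\chi$ is at distance more than $r_n$ from the complement of $O'$. All points of $\{T\}\times\supp\chi$ are then $\bar M$-regular, and so are all points of $[0,T]\times\supp\chi$ if $d(0)=0$ on $O'_\eps$. This bounds $\|\chi d\|_\beta$ as claimed.
\end{proof}

\end{document}
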